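\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Var}{Var}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\dfn}[1]{\textbf{#1}}

\begin{document}

\title[Path-connectedness for commuting diffeomorphisms]
{Path-connectedness for commuting diffeomorphisms of finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A problem going back to Rosenberg asks whether commuting diffeomorphisms of a
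one-dimensional manifold can be deformed to the identity without ceasing to commute.
Eynard-Bontemps and Navas showed that for $C^2$ diffeomorphisms this can be done
in the weaker class $C^{1+\mathrm{ac}}$.
We prove that no regularity has to be given up: the spaces of orientation-preserving
$C^2$ actions of $\Z^d$ on the interval and on the circle are path-connected in the $C^2$ topology.
On the interval we prove the same statement in class $C^r$ for every integer $r \geq 2$.
On the circle we show that a $C^2$ action with an irrational rotation number
is joined to an action by rotations through a path of its own conjugates.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An orientation-preserving diffeomorphism of the interval or the circle can be
moved to the identity along a straight line.
For several commuting diffeomorphisms this does not work, because straight lines
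do not preserve commutation.
Indeed, there is very little room to move.
By theorems of Denjoy, Kopell and Szekeres, commuting $C^2$ diffeomorphisms lie,
piece by piece, in a cyclic group or in a flow.
One would like to slow this flow down until it stops, but the flow can be less regular than
the diffeomorphisms one started with.
This happens on the circle because of small denominators~\cite{H,Y},
and on the interval near very degenerate fixed points~\cite{S}.
Is the space of $C^r$ actions of $\Z^d$ path-connected all the same?

Questions about the connectedness of these spaces were raised by Rosenberg in the 1970s.
They arise when one deforms codimension one foliations of $3$-manifolds, since the holonomy
along a torus is an action of $\Z^2$; see~\cite{Y,E} and the problem list~\cite{N3}.
Navas~\cite{N2} proved path-connectedness in class $C^1$.
Bonatti and Eynard-Bontemps~\cite{BE} proved that the space of $C^\infty$ actions on the interval
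is connected.
The closest results to ours are those of Eynard-Bontemps and Navas~\cite{EN1,EN2}, who showed that
any two $C^2$ actions, and later any two $C^{1+\mathrm{ac}}$ actions, are joined by a path of
$C^{1+\mathrm{ac}}$ actions.
Here $C^{1+\mathrm{ac}}$ means that the derivative is absolutely continuous.
Their paths control the second derivative in $L^1$, and this leaves open the problem in class $C^2$.

We solve the problem in class $C^2$ for both the interval and the circle.
For the interval we solve it in every finite class $C^r$ with $r \geq 2$.
The difficulty in finite regularity is that no derivative may be lost in any estimate.

\medskip

The results are arranged as follows.

Section~\ref{se:background} recalls the classical facts about abelian actions that we use.

Section~\ref{se:finite} treats actions with a finite orbit, for any integer $r \geq 2$.
We show that the space of $C^r$ actions of $\Z^d$ on the interval is path-connected
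(Theorem~\ref{th:interval}), and that every $C^r$ action on the circle with a finite orbit can be
joined to the trivial action (Theorem~\ref{th:finite}).
The idea is to replace the irregular flow containing the action by a $C^r$ flow which almost
contains it, and to interpolate linearly between their time coordinates.

Section~\ref{se:irrational} treats $C^2$ actions on the circle with an irrational rotation number.
We show that such an action has a continuous path of conjugates which converges in $C^2$ to an
action by rotations (Theorem~\ref{th:irrational}).
Averaging gives a sequence of such conjugates, and the main work is to join consecutive terms by
short paths (Proposition~\ref{pr:step}).
We deduce that the space of $C^2$ actions of $\Z^d$ on the circle is path-connected
(Theorem~\ref{th:main}).
We do not settle the case of $C^r$ actions on the circle with $r \geq 3$ and an irrational rotation
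number, and we do not address local connectedness.

Appendix~\ref{app} contains the two lemmas of analysis on which these sections rely.

\medskip

Throughout, diffeomorphisms preserve orientation, $r \geq 2$ is an integer, and $\T = \R/\Z$.
We put $\|v\|_r = \max_{0 \leq j \leq r} \sup |D^j v|$.
The letter $C$ denotes a positive constant which may change from line to line,
and $a \asymp b$ means that $C^{-1} \leq a/b \leq C$.

\section{Background on abelian actions}\label{se:background}

General references for this section are the memoir~\cite{H} and the book~\cite{N1}.

\begin{definition}
Let $M$ be a compact interval or $\T$.
The \dfn{space of $C^r$ actions} $\cA^r_d(M)$ is the set of homomorphisms $\Z^d \to \Diff^r_+(M)$.
The images $g_1, \ldots, g_d$ of a basis of $\Z^d$ are called \dfn{generators}, and they are used to
topologize $\cA^r_d(M)$ as a subspace of $\Diff^r_+(M)^d$.
\end{definition}

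Since $\Diff^r_+(M)$ is a topological group, this topology does not depend on the basis.
Since that group is also path-connected, we have:

\begin{lemma}\label{le:easy}
Actions which are conjugate in $\Diff^r_+(M)$ lie in the same path component of $\cA^r_d(M)$.
An action can be joined to the trivial one if its generators are powers of a single diffeomorphism,
or lie in a continuous one-parameter subgroup of $\Diff^r_+(M)$. \qed
\end{lemma}

\begin{proposition}[Kopell, H\"older]\label{pr:kopell}
Let $\Z^d$ act by $C^2$ diffeomorphisms on a compact interval, with no common fixed point in its
interior $J$.
Then there is a non-zero homomorphism $\alpha_J : \Z^d \to \R$ such that, for every $g$ and every
$x \in J$, the number $g(x) - x$ is positive, zero or negative according as $\alpha_J(g)$ is.
\end{proposition}

Indeed, Kopell's lemma~\cite{K} shows that an element with a fixed point in $J$ is the identity on $J$,
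and then H\"older's theorem on free actions applies; see~\cite{N1}.

\medskip

An action of $\Z^d$ on $\T$ preserves a probability measure $\mu$.
The lifts of its elements to $\R$ commute, and the translation number of a lift $g$ is
$\int (g - \id) \, d\mu$, which is additive in $g$.
If all rotation numbers are rational, then the action has a finite orbit.
Otherwise, the following applies.

\begin{theorem}[Denjoy, Denjoy--Koksma; see~\cite{H}]\label{th:denjoy}
Let $f \in \Diff^2_+(\T)$ have irrational rotation number $\alpha$.
Then $f$ is topologically conjugate to the rotation by $\alpha$, and its invariant probability
measure $\mu$ satisfies $\int \log Df \, d\mu = 0$.
If $q$ is the denominator of a convergent of $\alpha$ and $v : \T \to \R$ has bounded variation, then
\[
  \Bigl| \sum_{n=0}^{q-1} v \circ f^n - q \int v \, d\mu \Bigr| \leq \Var v .
\]
\end{theorem}

We call such a $q$ a \dfn{denominator} of $f$.
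We discard the first few convergents, so that the denominators are strictly increasing.
For consecutive convergents $p/q$ and $p'/q'$, we have
\begin{equation}\label{eq:cf}
  \frac{1}{2q'} < |q\alpha - p| < \frac{1}{q'}
  \qquad\text{and}\qquad
  \operatorname{dist}(n\alpha, \Z) \geq |q\alpha - p| \ \text{ for } 0 < n < q' .
\end{equation}

Finally, we need a theorem of Navas and Triestino, which builds on work of Douady and Yoccoz.

\begin{theorem}[\cite{NT}]\label{th:NT}
Let $f$ and $\mu$ be as in Theorem~\ref{th:denjoy}.
Every $f$-invariant continuous linear functional on $C^1(\T)$ is a multiple of $\mu$.
Equivalently, by the Hahn--Banach theorem, every $C^1$ function with $\mu$-mean zero is a $C^1$ limit
of functions $v \circ f - v$ with $v \in C^1(\T)$.
\end{theorem}

\section{Actions with a finite orbit}\label{se:finite}

In this section $r \geq 2$ is arbitrary.
As in~\cite{BE}, we cut an action at its most degenerate fixed points and deform the pieces separately.

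\subsection{Blocks}

\begin{definition}
A point is \dfn{flat} for a $C^r$ action if every element has the $r$-jet of the identity there.
A \dfn{block} is a $C^r$ action of $\Z^d$ on a compact interval or circle $I$ which has a common fixed
point and has no flat point outside $\partial I$.
A block is \dfn{small} if $I$ is an interval of length at most $1$, both of its endpoints are flat, and
\[
  \eps := \max_i \|g_i - \id\|_r \leq \eps_0 ,
\]
where $\eps_0 = \eps_0(r)$ is the constant of Lemma~\ref{le:log}.
\end{definition}

Fix a block, and let $Z$ be its set of common fixed points.

\begin{lemma}\label{le:block}
The set $Z$ is countable.
There are a generator $f$ and a homomorphism $\alpha : \Z^d \to \R$ with $\alpha(f) = 1$ and
$|\alpha(g_i)| \leq 1$ for all $i$, such that $\alpha_J$ is a multiple of $\alpha$ for every component
$J$ of $I \setminus Z$.
In particular, $Z$ is the fixed set of $f$, and $g_i(x)$ lies between $f^{-1}(x)$ and $f(x)$.
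\end{lemma}

\begin{proof}
Let $p \in Z \setminus \partial I$, and let $k \leq r$ be the least order at which some element
differs from the identity at $p$.
Put $\chi(g) = \log Dg(p)$ if $k = 1$, and $\chi(g) = D^k g(p)$ otherwise.
This is a non-zero homomorphism.
An element with $\chi(g) > 0$ has $p$ as an isolated fixed point, and on each side of $p$ the sign
of $g - \id$ is the same for all such elements.
So $p$ is isolated in $Z$.
Moreover, if $J$ is adjacent to $p$, then $\alpha_J$ has constant sign on $\{\chi > 0\}$, and so is a
multiple of $\chi$.
Any two components of $I \setminus Z$ are separated by finitely many points of $Z$, so all the
$\alpha_J$ are proportional.
Take for $f$ a generator at which $|\alpha_J|$ is largest, and normalize.
\end{proof}

Put $u = f - \id$, using on the circle the lift of $f$ which has fixed points.
We write $o(|u|^k)$ for a quantity which, at $x \in I \setminus Z$, is bounded in absolute value by
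$\Omega(|u(x)|)\,|u(x)|^k$, where $\Omega$ is bounded and non-decreasing and $\Omega(0+) = 0$.
In general, $\Omega$ and the constants $C$ depend on the block.
\emph{For a small block, it is part of each statement below that $C$ depends only on $r$ and that
$\Omega \leq C\eps$.}

\begin{proposition}\label{pr:field}
There is a $C^r$ vector field $\eta$ on $I$, vanishing on $Z$, whose flow $\phi^t(x) = \phi(t,x)$ satisfies
\[
  \eta \asymp u \qquad\text{and}\qquad \phi^1 - f = o(|u|^r)
\]
on $I \setminus Z$.
For a small block, $\|\eta\|_r \leq C\eps$.
\end{proposition}

\begin{proof}
For a small block, extend $u$ by zero and apply Lemma~\ref{le:log}.

In general, we first find $\eta$ near a given $p \in Z$.
Suppose that $Df(p) = 1$.
Extend $u$ past $\partial I$ if necessary.
The functions $s \mapsto \lambda^{-1} u(p + \lambda s)$, multiplied by a fixed bump function, tend to zero
in $C^r$ as $\lambda \to 0$, so Lemma~\ref{le:log} gives $\eta$ near $p$.
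Suppose instead that $Df(p) = \nu \neq 1$.
There are no resonances, so in a suitable polynomial coordinate $z$ centred at $p$ we have
$f(z) = \nu z + o(z^r)$.
Since $|u| \asymp |z|$, the field $(\log \nu)\, z \, \partial_z$ will do.

As $Z$ is compact and totally disconnected, it has a neighbourhood consisting of finitely many disjoint
closed arcs, each carrying one of these fields.
Extend to the rest of $I$ by any $C^r$ field with the sign of $u$.
\end{proof}

Since $\eta \circ \phi^t = \eta \cdot D\phi^t$, we have $u \circ \phi^t \asymp u$ for bounded $t$.
We will use this without comment.

\subsection{Time functions}

For a bounded $C^r$ function $\beta$ on $I \setminus Z$, write $\phi^\beta$ for the map
$x \mapsto \phi(\beta(x), x)$.

\begin{lemma}\label{le:time}
The following are equivalent, each being required for $1 \leq j \leq r$:
\begin{enumerate}
\item $D^j \phi^\beta - (\partial_x^j \phi)(\beta, \cdot) = o(|u|^{r-j})$;
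\item $D^j \beta = o(|u|^{r-1-j})$;
\item $(\eta D)^j \beta = o(|u|^{r-1})$.
\end{enumerate}
The implications are uniform over families of functions $\beta$ with a common bound.
\end{lemma}

\begin{proof}
The flow $\phi$ is $C^r$ in both variables.
By the chain rule, the left side of (1) equals $(\eta \circ \phi^\beta)\, D^j\beta + R_j$, where each term
of $R_j$ is a bounded function times a non-empty product of derivatives $D^i \beta$ with $1 \leq i < j$.
If (2) holds at orders below $j$, then these derivatives are bounded and are $o(|u|^{r-j})$, and hence so
is $R_j$.
Thus (1) and (2) are equivalent, by induction on $j$.

Next, $(\eta D)^j = \sum_{i=1}^j c_{ij}\, \eta^i D^i$, where $c_{jj} = 1$ and the $c_{ij}$ are polynomials
in the bounded functions $\eta^{k-1} D^k \eta$ with $1 \leq k < j$.
So (2) and (3) are equivalent.
\end{proof}

The next lemma says that the whole action is close to the flow, and not just $f$.

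\begin{lemma}\label{le:generators}
Each generator $g$ equals $\phi^{\beta_g}$ on $I \setminus Z$, for a bounded $C^r$ function $\beta_g$
satisfying the conditions of Lemma~\ref{le:time}.
Moreover, $\beta_f - 1 = o(|u|^{r-1})$.
\end{lemma}

\begin{proof}
Put $\beta_g(x) = \int_x^{g(x)} dy/\eta(y)$.
We have $u \circ f \asymp u$, and a fundamental interval of $f$ which meets $[x, f(x)]$ lies between
$f^{-1}(x)$ and $f^2(x)$.
So $u$ varies by a bounded factor between $f^{-1}(x)$ and $f(x)$, and $\beta_g$ is bounded by
Lemma~\ref{le:block}.
The estimate for $\beta_f - 1$ follows from $\phi^{\beta_f} - \phi^1 = o(|u|^r)$.

We check condition (1) at a point $x_0$.
Let $s = \beta_g(x_0)$, $v = g - \phi^s$ and $x_i = f^i(x_0)$ for $0 \leq i \leq r$, and let $u$ stand for
$u(x_0)$.
Since $g$ commutes with $f$, Proposition~\ref{pr:field} gives
\[
  g(x_i) = f^i(\phi^s(x_0)) = \phi^{s+i}(x_0) + o(|u|^r) = \phi^s(x_i) + o(|u|^r) .
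\]
The oscillation of $D^r v$ between $x_0$ and $x_r$ is $o(1)$, because $D^r g$ and $\partial_x^r \phi$ are
uniformly continuous for bounded times.
(For a small block they are also bounded by $C\eps$.)
Hence the Taylor polynomial of $v$ of degree $r$ at $x_0$ is $o(|u|^r)$ at the $r+1$ points $x_i$.
The distances between these points are comparable to $|u|$, so Lagrange interpolation gives
$D^j v(x_0) = o(|u|^{r-j})$, which is (1).
\end{proof}

\subsection{The deformation}

\begin{proposition}\label{pr:deform}
Every block can be joined to the trivial action by a path in $\cA^r_d(I)$ along which the points of $Z$
remain fixed and flat endpoints remain flat.
For a small block, the generators stay within $C\eps$ of the identity in $C^r$.
\end{proposition}

\begin{proof}
Let $J$ be a component of $I \setminus Z$, and identify it with $\R$ by a coordinate $\theta$ with
$d\theta = dx/\eta$.
A generator $g$ becomes $G = \id + b_g$, where $b_g$ is $\beta_g$ in the new coordinate, and $f$ becomes
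$F = \id + b_f$.
By Lemma~\ref{le:generators}, the function $b_f - 1$ and the derivatives of $b_g$ of orders $1$ to $r$ are
$o(|u|^{r-1})$.
Also $DF = Df \cdot \eta / (\eta \circ f) \asymp 1$.

We first linearize the action on $J$, by the classical limit of Szekeres and Sergeraert (see~\cite{S}).
For $x \in J$ we have $\sum_{i \geq 0} |u(f^i(x))|^{r-1} \leq C|J|$.
Consider the sums
\[
  F^n - n - \id = \sum_{i<n} (b_f - 1) \circ F^i
  \qquad\text{and}\qquad
  \log DF^n = \sum_{i<n} (\log DF) \circ F^i .
\]
They are uniformly bounded and converge locally uniformly.
By induction on $j \leq r-1$, so does the $j$th derivative of the second sum, because the derivatives of
$F^i$ of orders $1$ to $j$ are bounded by the previous steps.
So $F^n - n$ converges to a $C^r$ diffeomorphism $h$ of $\R$, and
\begin{equation}\label{eq:h}
  |h - \id| \leq C, \qquad |\log Dh| \leq C, \qquad |D^j h| \leq C \quad (1 \leq j \leq r),
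\end{equation}
with $C$ independent of $J$.

Since $D\beta_g$ is bounded, $b_g$ has limits at $\pm\infty$.
From $F^n \circ G = F^n + b_g \circ F^n$ we get $h \circ G = h + b_g(+\infty)$.
So $h$ conjugates the action to an action by translations.
The translation length is a homomorphism whose sign is determined by that of $\alpha_J$ and which takes
the value $1$ at $f$, so it is $\alpha$.
By~\eqref{eq:h}, $G^n - \id - n\alpha(g)$ is bounded independently of $n$, so $b_g(-\infty) = \alpha(g)$ as well.
Thus $\beta_g - \alpha(g)$ vanishes at both ends of every $J$, and
\begin{equation}\label{eq:beta}
  |\beta_g(x) - \alpha(g)| \leq C \operatorname{dist}(x, Z) .
\end{equation}

Now put $h_t = (1-t)\id + t h$ for $0 \leq t \leq 1$.
These diffeomorphisms and their inverses satisfy~\eqref{eq:h}, uniformly in $t$.
Since $h_t \circ G = h_t + (1-t) b_g + t\alpha(g)$, we have
\begin{equation}\label{eq:key}
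  h_t \circ G \circ h_t^{-1} = \id + (1-t)\, b_g \circ h_t^{-1} + t \alpha(g) .
\end{equation}
Let $g_t$ be given by~\eqref{eq:key} on each $J$, and by the identity on $Z$.
For each $t$, these maps commute with one another.

The conjugacies $h_t$ need not be differentiable at $Z$, but we claim that the maps $g_t$ are $C^r$.
Write $g_t = \phi^{\beta_{g,t}}$.
By~\eqref{eq:key} and the bounds on $h_t^{-1}$, the functions $\beta_{g,t}$ satisfy~\eqref{eq:beta} and
condition (3) of Lemma~\ref{le:time}, uniformly in $t$.
So condition (1) holds too, and for $0 \leq j \leq r$,
\[
  D^j g_t(x) - D^j \phi^{\alpha(g)}(x) \longrightarrow 0 \quad\text{as } x \to Z, \text{ uniformly in } t .
\]
Hence $(t,x) \mapsto D^j g_t(x)$ extends continuously to $[0,1] \times I$.
As $Z$ is countable, these extensions are the derivatives of $g_t$ on all of $I$.
So $g_t$ is a continuous path in $\Diff^r_+(I)$ from $g$ to $\phi^{\alpha(g)}$, and its $r$-jet along $Z$
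does not depend on $t$.

We finish with the path $\phi^{s\alpha(g)}$, where $s$ goes from $1$ to $0$.
At a flat endpoint the $r$-jet of $\eta$ vanishes, since $\eta \asymp u$, so the endpoint remains flat.
For a small block, $\|\phi^s - \id\|_r \leq C\eps$ for bounded $s$.
Together with condition (1), this gives the last assertion.
\end{proof}

\begin{theorem}\label{th:interval}
For all integers $r \geq 2$ and $d \geq 1$, the space $\cA^r_d([0,1])$ is path-connected.
\end{theorem}

\begin{proof}
Given an action, let $E$ be the closed set of its flat points.
The closure $I$ of each component of $[0,1] \setminus E$ carries a block.
The derivatives of $g_i - \id$ up to order $r$ are uniformly continuous and vanish on $E$.
So all but finitely many of these blocks are small, and their sizes $\eps_I$ tend to zero.

Let $g_{I,t}$ be the path of a generator $g$ given by Proposition~\ref{pr:deform}, extended by the identity
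outside $I$.
This is a continuous path of $C^r$ diffeomorphisms of $[0,1]$, because flat endpoints remain flat.
The terms of $\sum_I (g_{I,t} - \id)$ are supported on intervals with disjoint interiors, and all but
finitely many have $C^r$ norm at most $C\eps_I$.
So the sum converges in $C^r$, uniformly in $t$.
Adding the identity gives a path from the given action to the trivial one.
\end{proof}

\begin{theorem}\label{th:finite}
Every action in $\cA^r_d(\T)$ with a finite orbit can be joined to the trivial action by a path in
$\cA^r_d(\T)$.
\end{theorem}

\begin{proof}
Suppose first that there is a common fixed point.
If no point is flat, the action is a block.
Otherwise, cut the circle at a flat point and argue as in Theorem~\ref{th:interval}.
In both cases we get a path along which the common fixed points remain fixed.

In general, choose lifts of the generators.
Together with the unit translation $T$, they define an action of $\Z^{d+1}$ on $\R$.
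The translation number maps this group onto $\frac{1}{n}\Z$ for some $n \geq 1$.
So $\Z^{d+1} = \langle s \rangle \times \Gamma_0$, where $s$ has translation number $1/n$ and the kernel
$\Gamma_0 \cong \Z^d$ fixes a point $x_0$ of the lifted finite orbit.
Write $T = s^n \gamma$ with $\gamma \in \Gamma_0$.

The group $\Gamma_0$ acts with a common fixed point on the $C^r$ circle $\R/\langle s \rangle$.
Apply the first paragraph, and lift the resulting path so that $x_0$ remains fixed.
This deforms the action of $\Z^{d+1}$ on $\R$, keeping $s$ unchanged, until $\Gamma_0$ acts trivially.
At time $t$, the element $T$ acts by a map $T_t$ which sends $s^j(x_0)$ to $s^{j+n}(x_0)$ for every $j$.
Choose a smooth non-decreasing function $\sigma$, equal to $0$ near $-\infty$ and to $1$ near $+\infty$,
with $D\sigma > 0$ on $[x_0, s^n(x_0)]$.
The locally finite sum
\[
  \psi_t = \sum_{j < 0} \sigma \circ T_t^j + \sum_{j \geq 0} (\sigma \circ T_t^j - 1)
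\]
is a $C^r$ diffeomorphism of $\R$, depends continuously on $t$, and satisfies $\psi_t \circ T_t = \psi_t + 1$.
Conjugating by $\psi_t$ therefore gives a path in $\cA^r_d(\T)$.
It starts at a conjugate of the given action, and it ends at an action whose generators are powers of a
single diffeomorphism.
Now apply Lemma~\ref{le:easy}.
\end{proof}

\section{Actions with an irrational rotation number}\label{se:irrational}

Fix an action in $\cA^2_d(\T)$ in which some element has irrational rotation number.
Then some generator does.
After multiplying by it those generators whose rotation number is rational, we may assume that the
translation numbers $\alpha_1, \ldots, \alpha_d$ of chosen lifts of $g_1, \ldots, g_d$ are all irrational.
A homeomorphism commuting with an irrational rotation is a rotation.
So Theorem~\ref{th:denjoy} gives a topological coordinate $\tau$ on the circle with
$\tau \circ g_j = \tau + \alpha_j$ for all $j$, and $d\tau$ is the invariant measure.

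Put $V = \max_j \Var(\log Dg_j)$.
In this section, constants depend only on $V$ and $d$.

\subsection{Metrics}

We describe a conjugacy by its derivative.

\begin{definition}
A \dfn{metric} is a positive $1$-form $m$ of class $C^1$ on $\T$.
Its \dfn{normalization} is $m / \int m$.
For $g$ in the action, define $\ell_m(g) \in C^1(\T)$ by $g^* m = e^{\ell_m(g)} m$.
The \dfn{nonlinearity} of $m$ is
\[
  \|m\| = \Bigl( \int m \Bigr) \max_j \, \sup \Bigl| \frac{d\ell_m(g_j)}{m} \Bigr| .
\]
We say that $m$ is \dfn{tame} if $\Var \ell_m(g_j) \leq V$ for all $j$.
\end{definition}

Neither $\ell_m$ nor $\|m\|$ changes when $m$ is multiplied by a constant.
The function $\ell_m(g_j)$ differs from $\log Dg_j$ by a coboundary, so it has mean zero for $d\tau$.
If $h \in \Diff^2_+(\T)$ is an arc length coordinate for the normalization of $m$, then
\begin{equation}\label{eq:norm}
  \|m\| = \max_j \, \sup | D \log D (h g_j h^{-1}) | .
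\end{equation}
So our aim is to find a path of metrics along which the nonlinearity tends to zero.
It will be made of the following segments.

\begin{lemma}\label{le:segment}
Let $m_0$ and $m_1$ be metrics with $R^{-1} \leq m_1/m_0 \leq R$.
Then the metrics $m_s = m_0^{1-s} m_1^s$, for $0 \leq s \leq 1$, satisfy
$\|m_s\| \leq R^2 \max(\|m_0\|, \|m_1\|)$.
\end{lemma}

\begin{proof}
We have $\ell_{m_s} = (1-s)\ell_{m_0} + s\ell_{m_1}$, and the normalizations of $m_0$ and $m_1$ are at most
$R^2$ times that of $m_s$.
\end{proof}

\subsection{Averaging}

For an element $f$ of the action, let
\[
  A^f_n m = \Bigl( \prod_{i=0}^{n-1} (f^i)^* m \Bigr)^{1/n} .
\]
Geometric means of this kind were used for the same purpose in lower regularity in~\cite{N2,EN1}.
The operators $A^f_n$ commute with one another, and
\begin{equation}\label{eq:average}
  \ell_{A^f_n m}(g) = \frac{1}{n} \sum_{i<n} \ell_m(g) \circ f^i .
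\end{equation}
In particular, they preserve tameness.
Suppose that $m$ is tame, $f$ is a generator and $q$ is a denominator of $f$.
Then $|\ell_m(f^q)| \leq V$ by Theorem~\ref{th:denjoy}, and $\ell_{A^f_q m}(f) = \ell_m(f^q)/q$.
Therefore
\begin{equation}\label{eq:balanced}
  |\ell_{A^f_q m}(f^n)| \leq V \qquad\text{for } 0 \leq n \leq q .
\end{equation}

\begin{lemma}\label{le:u}
Let $m$ be a normalized tame metric, and let $q < N$ be consecutive denominators of a generator $f = g_i$.
Put $\kappa = \operatorname{dist}(q\alpha_i, \Z)$, let $J(x)$ be the arc of $\tau$-length $\kappa$ starting
at $x$, and put $u(x) = \kappa^{-1} \int_{J(x)} m$.
Then:
\begin{enumerate}[(a)]
\item $(f^n)^* m \asymp (u \circ f^n)\, m/u$ for $0 \leq n \leq N$;
\item $u(x) \asymp u(y)$ whenever $|\tau(x) - \tau(y)| \leq C/N$;
\item $\int u \, d\tau = 1$ and $\int m/u \asymp 1$;
\item both $\frac{1}{N} \sum_{n<N} (f^n)^* m$ and the normalization of $A^f_N m$ are comparable to $m/u$.
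\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:cf}, $\kappa \asymp 1/N$.
Every $g$ in the action maps $J(x)$ to $J(g(x))$, so
\begin{equation}\label{eq:mvt}
  \log u(g(x)) - \log u(x) = \ell_m(g)(y) \quad\text{for some } y \in J(x) .
\end{equation}
By~\eqref{eq:cf}, the arcs $f^n(J(x))$ with $0 \leq n < N$ have disjoint interiors.
So the oscillation of $\ell_m(f^n)$ on $J(x)$ is at most $V$ for $n \leq N$, which gives (a).

The arcs $f^{\pm q}(J(x))$ are adjacent to $J(x)$, and have comparable $m$-length since
$|\ell_m(f^q)| \leq V$.
If $|\tau(x) - \tau(y)| \leq \kappa$, these three arcs cover $J(y)$.
Symmetry and iteration give (b).

The first part of (c) is Fubini's theorem.
By (b), $\int_{J(x)} m/u \asymp \kappa$, and integrating this against $d\tau$ gives the second part.

The points $n\alpha_i$ with $0 \leq n < N$ are, modulo $1$, within $1/N$ of distinct multiples of $1/N$.
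So (b) and (c) show that $\frac{1}{N} \sum_{n<N} u \circ f^n \asymp 1$, and that
$\frac{1}{N} \sum_{n<N} \log u \circ f^n$ is within $C$ of the constant $\int \log u \, d\tau$.
Now (d) follows from (a) and (c).
\end{proof}

\begin{corollary}\label{co:average}
Let $N$ run through the denominators of a generator $f$.
Then $\|A^f_N m\| \leq C\|m\|$ for every tame metric $m$, and $\|A^f_N \, dx\| \to 0$ as $N \to \infty$.
\end{corollary}

\begin{proof}
Take $m$ to be normalized, and let $m'$ be the normalization of $A^f_N m$.
For a continuous $1$-form $c$, write $S_N c = \frac{1}{N} \sum_{n<N} (f^n)^* c$.
Lemma~\ref{le:u}(d) gives
\begin{equation}\label{eq:bounded}
  \sup |S_N c / m'| \leq C \sup |c/m| .
\end{equation}
Since $d\ell_{m'}(g_j) = S_N \, d\ell_m(g_j)$, this proves the first claim.

Now let $m = dx$.
If $c = f^* a - a$ with $a$ a continuous $1$-form, then $S_N c = ((f^N)^* a - a)/N$, and $Df^N \leq e^V$.
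So
\[
  \sup |S_N c / m'| \leq C \sup |a/m| \cdot \max u / N \leq C \sup |a/m| \cdot \max_x |J(x)| ,
\]
which tends to zero.
By Theorem~\ref{th:NT}, $d\ell_m(g_j)$ is a uniform limit of such forms $c$, and~\eqref{eq:bounded} gives
the second claim.
\end{proof}

\subsection{Joining consecutive averages}

When $N/q$ is large, the function $u$ can be very far from constant, and Lemma~\ref{le:segment} says
nothing useful about the pair $m$, $A^f_N m$.
We will instead flatten $u$ gradually, by convolving a periodic model of it with the Poisson kernel.

\begin{proposition}\label{pr:step}
For each $j$, let $q_j < q_j'$ be consecutive denominators of $g_j$.
Choose $i$ with $q_i'$ minimal, and put $f = g_i$ and $N = q_i'$.
Let $m = A^{g_1}_{q_1} \cdots A^{g_d}_{q_d} \, dx$, and suppose that $\|m\| \leq \eps$, where $0 < \eps \leq 1$.
Then $m$ can be joined to $A^f_N m$ by a $C^1$-continuous path of metrics of nonlinearity at most $C\eps$.
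\end{proposition}

\begin{proof}
Normalize $m$, put $q = q_i$, and let $\kappa$ and $u$ be as in Lemma~\ref{le:u}.
We regard $u$ as a function of $\tau$.
Write $\alpha_j = p_j/q_j + \delta_j$, where $p_j/q_j$ is the convergent, and put
$\delta = \max_j |\delta_j|$ and $K = \eps/\delta$.
By~\eqref{eq:cf} and the choice of $i$,
\begin{equation}\label{eq:delta}
  q_j |\delta_j| \leq \frac{1}{N}, \qquad \frac{1}{2qN} \leq \delta \leq \frac{1}{N}, \qquad K \leq 2qN .
\end{equation}

\emph{Step 1: a $C^2$ substitute for $\tau$.}
Let $m'$ be the normalization of $A^f_N m$.
Since $\Var \ell_m(g_j) \leq \eps$, Theorem~\ref{th:denjoy} and~\eqref{eq:average} give
$|\ell_{m'}(g_j)| \leq \eps/N$.
Let $y$ be the lifted arc length coordinate of $m'$ for which $\int (y - \tau)\, d\tau = 0$.
Following Herman~\cite{H}, put
\[
  \theta = \frac{1}{N} \sum_{n<N} (y \circ f^n - n\alpha_i)
  \qquad\text{and}\qquad
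  e_j = \theta \circ g_j - \theta - \alpha_j .
\]
Then $\theta$ is a $C^2$ coordinate, and $d\theta \asymp m' \asymp m/u$.
The functions $\theta - \tau$ and $e_j$ are Birkhoff averages of $y - \tau$ and of
$y \circ g_j - y - \alpha_j$.
These have mean zero, and their variations are at most $2$ and $C\eps/N$.
Moreover, $|d(y \circ g_j - y)| \leq C\eps\, m'/N$.
So Theorem~\ref{th:denjoy} and~\eqref{eq:delta} give
\begin{equation}\label{eq:theta}
  |\theta - \tau| \leq \frac{2}{N}, \qquad
  |e_j| \leq \frac{C}{N^2} \leq C\delta, \qquad
  |de_j| \leq \frac{C\eps}{N} \, d\theta .
\end{equation}

\emph{Step 2: a periodic model for $u$.}
Let $Q$ be the least common multiple of the $q_j$.
We construct a smooth function $L$ of period $1/Q$ such that
\begin{equation}\label{eq:L}
  e^L \asymp u, \qquad |L''| + |L'|^2 \leq CK e^L, \qquad K/N^2 \leq C e^L .
\end{equation}
Since the averaging operators commute, \eqref{eq:balanced} applies to $m$ and each $g_j$.
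With~\eqref{eq:mvt}, it gives $u(\tau + n\alpha_j) \asymp u(\tau)$ for $0 \leq n \leq q_j$.
By~\eqref{eq:delta} and Lemma~\ref{le:u}(b), we may replace $\alpha_j$ here by $p_j/q_j$.
Every multiple of $1/Q$ is, modulo $1$, a sum of $d$ terms $n_j p_j/q_j$ with $0 \leq n_j < q_j$.
Hence $u(\tau + a/Q) \asymp u(\tau)$ for all $a \in \Z$.

Let $\rho$ be a smooth probability density supported in $[-1/N, 1/N]$, with $\int |\rho'| \leq CN$, and put
\[
  L_0(\tau) = \frac{1}{Q} \sum_{a=0}^{Q-1} (\rho * \log u)(\tau + a/Q) .
\]
Then $e^{L_0} \asymp u$.
An arc of $\tau$-length $3/N$ has $m$-length at most $Cu/N$.
So by~\eqref{eq:mvt}, the function $\log u(\cdot + \alpha_j) - \log u$ has oscillation at most $C\eps u/N$ on
an interval of length $2/N$.
Convolving with $\rho'$ and using the periodicity of $L_0$, we find
\[
  |L_0'(\tau + \delta_j) - L_0'(\tau)| = |L_0'(\tau + \alpha_j) - L_0'(\tau)| \leq C\eps\, u(\tau) .
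\]
Choose $j$ with $|\delta_j| = \delta$, and define $L(\tau) = \delta_j^{-1} \int_0^{\delta_j} L_0(\tau + s)\, ds$.
Then $e^L \asymp u$ and $|L''| \leq CKe^L$, and the bound on $L'$ follows from Lemma~\ref{le:poisson}.
In particular, $e^{-L/2}$ is $C\sqrt{K}$-Lipschitz.
It has period $1/q$, and it is at most $C$ somewhere because $\int u \, d\tau = 1$.
By~\eqref{eq:delta}, $e^{-L/2} \leq C + C\sqrt{K}/q \leq C\sqrt{N/q}$.
So $K/N^2 \leq 2q/N \leq Ce^L$, which completes the proof of~\eqref{eq:L}.

\emph{Step 3: the intermediate metrics.}
For $0 < t \leq 1/(2q)$, let $n = \lceil t/\kappa \rceil$, so that $q(n-1) \leq N$.
Write $Bv = \frac{1}{n} \sum_{k<n} v(\cdot + kq\alpha_i)$, and recall that $q\alpha_i \equiv \pm\kappa$ modulo $1$.
With $P_t$ the Poisson kernel of Lemma~\ref{le:poisson}, define
\[
  U_t = P_t * e^L, \qquad \Lambda = \log U_t - BL, \qquad
  m_t = e^{\Lambda \circ \theta} \, A^{f^q}_n m .
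\]
By Lemma~\ref{le:u}(b), the functions $e^L$, $e^{BL}$, $Be^L$ and $U_t$ change by a bounded factor over
distances $C/N$.
So up to such a factor it does not matter whether they are evaluated at $\tau$ or at $\theta$.
Since $P_t \geq 1/(2\pi t)$ on $[-t,t]$, the same property of $e^L$ gives $Be^L \leq CU_t$.
Lemma~\ref{le:u}(a) now shows that
\begin{equation}\label{eq:mt}
  m_t \asymp U_t(\theta)\, d\theta, \qquad \int m_t \asymp 1, \qquad
  \frac{1}{n} \sum_{k<n} (f^{kq})^* m \leq C U_t(\theta)\, d\theta .
\end{equation}
We also have
\begin{equation}\label{eq:Lambda}
  |\Lambda''| + |\Lambda'|^2 \leq CKU_t \qquad\text{and}\qquad K/N^2 \leq CU_t .
\end{equation}
Indeed, the first bound holds for $\log U_t$ by Lemma~\ref{le:poisson}, and for $BL$ by~\eqref{eq:L},
the Cauchy--Schwarz inequality and $Be^L \leq CU_t$.
The second follows from~\eqref{eq:L}.

Since $\Lambda$ has period $1/Q$,
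\[
  \ell_{m_t}(g_j) = \frac{1}{n} \sum_{k<n} \ell_m(g_j) \circ f^{kq}
     + \Lambda(\theta + \delta_j + e_j) - \Lambda(\theta) .
\]
By~\eqref{eq:mt}, the differential of the first term is bounded by $C\eps\, U_t \, d\theta$.
The differential of the rest is
\[
  \bigl( \Lambda'(\theta + \delta_j + e_j) - \Lambda'(\theta) \bigr) d\theta
    + \Lambda'(\theta + \delta_j + e_j) \, de_j .
\]
By~\eqref{eq:theta} and~\eqref{eq:Lambda}, this is bounded by
\[
  C \Bigl( \delta K U_t + \frac{\eps}{N} \sqrt{K U_t} \Bigr) d\theta \leq C\eps\, U_t \, d\theta .
\]
Comparing with~\eqref{eq:mt}, we conclude that $\|m_t\| \leq C\eps$ for all $t$.

\emph{Step 4: the path.}
Since $P_{t/2} \asymp P_t$, we have $m_{t/2} \asymp m_t$.
For $t = 1/(2q)$ we have $U_t \asymp 1$, because $e^L$ has period $1/q$ and mean comparable to $1$.
So in that case $m_t \asymp d\theta \asymp m'$.
As $t \to 0$, we have $n = 1$ and $\Lambda \to 0$ uniformly, so $m_t \asymp m$ for small $t$.
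By repeatedly halving $t$, we therefore obtain a finite chain of metrics from $m'$ to $m$, each of
nonlinearity at most $C\eps$ and each comparable to the next.
(For $m'$, use Corollary~\ref{co:average}.)
Lemma~\ref{le:segment} joins consecutive terms, with a bound that does not depend on the length of the chain.
\end{proof}

\begin{theorem}\label{th:irrational}
Let $g_1, \ldots, g_d$ be commuting $C^2$ diffeomorphisms of $\T$, at least one of which has irrational
rotation number.
Then there is a continuous path $(h_s)_{s \geq 0}$ in $\Diff^2_+(\T)$, with $h_0 = \id$, such that each
$h_s g_j h_s^{-1}$ converges in $C^2$ to a rotation as $s \to \infty$.
\end{theorem}

\begin{proof}
We may change the generators as at the start of this section.
Begin with any tuple $(q_1, \ldots, q_d)$ of denominators, and repeatedly replace $q_i$ by $q_i'$, where $i$
is chosen with $q_i'$ minimal.
Every entry tends to infinity.
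Let $m_0, m_1, \ldots$ be the resulting metrics $A^{g_1}_{q_1} \cdots A^{g_d}_{q_d}\, dx$.
By Corollary~\ref{co:average},
\[
  \|m_k\| \leq C^{d-1} \|A^{g_1}_{q_1}\, dx\| \longrightarrow 0 .
\]

Suppose that $m_{k+1}$ is obtained from $m_k$ by replacing the denominator $q$ of $f$ by $N$.
Then $A^f_N m_k = A^f_q m_{k+1}$.
By~\eqref{eq:balanced}, we have $|\ell_{m_{k+1}}(f^n)| \leq V$ for $n \leq N$, so this metric is comparable
to $m_{k+1}$.
For large $k$, Proposition~\ref{pr:step} and Lemma~\ref{le:segment} thus join $m_k$ to $m_{k+1}$ by a path,
and the maximum nonlinearity along this path tends to zero as $k \to \infty$.
Concatenate these paths, preceded by any path from $dx$ to the first of the metrics involved.
Let $h_s$ be the corresponding normalized arc length coordinates based at $0$.

By~\eqref{eq:norm}, the maps $G_s = h_s g_j h_s^{-1}$ satisfy $D \log DG_s \to 0$ uniformly.
Both $\log DG_s$ and $G_s - \id - \alpha_j$ vanish somewhere, so $G_s$ converges in $C^2$ to the rotation by
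$\alpha_j$.
\end{proof}

\begin{theorem}\label{th:main}
For every $d \geq 1$, the spaces $\cA^2_d([0,1])$ and $\cA^2_d(\T)$ are path-connected.
\end{theorem}

\begin{proof}
The interval is covered by Theorem~\ref{th:interval}, and circle actions with a finite orbit by
Theorem~\ref{th:finite}.
Any other action is joined to an action by rotations by Theorem~\ref{th:irrational}, and then to the trivial
action by Lemma~\ref{le:easy}.
\end{proof}

\appendix
\section{Two lemmas of analysis}\label{app}

The first lemma finds a $C^r$ vector field whose time-one map is as close to a given $C^r$ diffeomorphism as
Section~\ref{se:finite} requires.
Approximating a map near the identity by a flow through polynomial interpolation is a known technique; see,
for example,~\cite{GV}.
What we need in addition is that no derivative is lost and that the estimates are uniform near all fixed points.

\begin{lemma}\label{le:log}
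There are $\eps_0 > 0$ and $C$, depending only on $r$, with the following property.
Let $u : \R \to \R$ be a compactly supported $C^r$ function with $\|u\|_r \leq \eps \leq \eps_0$.
Put $f = \id + u$ and
\[
  \omega(\sigma) = \eps\sigma + \sup_{|y - z| \leq \sigma} |D^r u(y) - D^r u(z)| .
\]
Then there is a Lipschitz vector field $\eta$ with the same zeros as $u$, and with $\eta \asymp u$ elsewhere,
whose time-one map satisfies
\[
  |\exp \eta - f| \leq C \omega(|u|)\, |u|^r .
\]
On any interval containing only countably many zeros of $u$, the field $\eta$ is $C^r$ and $\|\eta\|_r \leq C\eps$.
\end{lemma}

\begin{proof}
Let $\cP$ be the space of polynomials of degree at most $r$.
Fix $x$, and write $\sigma = |u(x)|$ and $\omega = \omega(\sigma)$.
Note that changing $\sigma$ by a bounded factor changes $\omega$ by a bounded factor.
Give $\cP$ the $C^r$ norm on $[x-1, x+1]$.
Let $\Pi_x : C^r([x-1,x+1]) \to \cP$ be Hermite interpolation at the nodes $x + k u(x)$, $0 \leq k \leq r$.
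By the Hermite--Genocchi formula for divided differences, $\Pi_x$ is uniformly bounded, and $\Pi_x v$ depends
continuously on $v$ and on the nodes, even when they coincide.

The map $X \mapsto \Pi_x(\exp X - \id)$ is defined near $0 \in \cP$.
It fixes $0$, its derivative there is the identity, and its second derivative is uniformly bounded.
By the inverse function theorem, there is a unique small $X_x \in \cP$ with $\Pi_x(\exp X_x - f) = 0$.
It has norm at most $C\eps$ and depends continuously on $x$.
By Rolle's theorem, each derivative of $\exp X_x - f$ of order at most $r$ vanishes within $r\sigma$ of $x$.
The $r$th derivative has oscillation at most $C\omega$ at this scale, so
\begin{equation}\label{eq:local}
  |\exp X_x - f| \leq C\omega\sigma^r \quad\text{within distance $(r+10)\sigma$ of $x$.}
\end{equation}

Suppose that $\sigma > 0$ and $|y - x| \leq 5\sigma$.
We claim that
\begin{equation}\label{eq:compare}
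  |D^j(X_y - X_x)| \leq C\omega\sigma^{r-j} \quad\text{on } [x - 2\sigma, x + 2\sigma], \quad 0 \leq j \leq r .
\end{equation}
Use the coordinate $s = (z - x)/u(x)$.
Since $u(y)/u(x) = 1 + O(\eps)$, both fields become polynomials in $s$ within $C\eps$ of the constant field $1$.
By~\eqref{eq:local}, their time-one maps differ by at most $C\omega\sigma^{r-1}$ on $[-1,1]$.
The derivative of $\exp : \cP \to C^0([-1,1])$ at $1$ is $Y \mapsto \int_0^1 Y(\cdot + t)\, dt$, which is injective.
So $\exp$ is bi-Lipschitz near $1$, and~\eqref{eq:compare} follows by scaling back.

On each component of $\{u \neq 0\}$, choose an orbit $y_n = f^n(y_0)$, $n \in \Z$.
Choose a smooth partition of unity $\chi_n$, with $\chi_n$ supported between $y_{n-1}$ and $y_{n+1}$ and
$|D^j \chi_n| \leq C|u|^{-j}$ for $j \leq r$.
Put $\eta = \sum_n \chi_n X_{y_n}$ there, and put $\eta = 0$ on $\{u = 0\}$.
By~\eqref{eq:compare},
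\[
  |D^j(\eta - X_x)| \leq C\omega\sigma^{r-j} \quad\text{on } [x - 2\sigma, x + 2\sigma], \quad 0 \leq j \leq r .
\]
For $j = 0$ this gives $\eta \asymp u$.
Since $\exp X_x(x) = f(x)$, it also gives the bound on $\exp \eta - f$, by Gronwall's inequality.
Finally, $\omega \to 0$ as $\sigma \to 0$.
So $D^j\eta$ extends continuously to each zero $p$ of $u$, with value $D^j X_p(p)$, and it is bounded by $C\eps$.
For $j = 0$ this value is zero, because $\exp X_p$ fixes $p$.
Thus $\eta$ is Lipschitz.
On an interval containing countably many zeros, the continuous extensions are the derivatives of $\eta$.
\end{proof}

The second lemma is used in Section~\ref{se:irrational}.

\begin{lemma}\label{le:poisson}
Let $L : \R \to \R$ be smooth and periodic, with $|L''| \leq Ke^L$ for some $K > 0$.
Then $|L'|^2 \leq 2Ke^L$.
Moreover, let $P_t(s) = \frac{t}{\pi(t^2 + s^2)}$ and $U = P_t * e^L$, where $t > 0$.
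Then
\[
  |(\log U)''| + |(\log U)'|^2 \leq CKU ,
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
From a given point, move in the direction in which $L$ decreases until reaching a critical point.
Integrating $L'L''$ along the way gives $\frac{1}{2}|L'|^2 \leq Ke^L$.
So $w = e^L$ satisfies $|w'| \leq \sqrt{2K}\, w^{3/2}$ and $|w''| \leq 3Kw^2$, and $w^{-1/2}$ is
$\sqrt{K/2}$-Lipschitz.

By translation, it suffices to work at $0$.
Put $R = (KU(0))^{-1/2}$.
We must show that $|D^j U(0)| \leq C R^{-j} U(0)$ for $j = 1, 2$.
We have $|D^j P_t(s)| \leq C(t + |s|)^{-j} P_t(s)$, and this settles the case $t \geq R/4$.

Suppose that $t < R/4$.
Since $P_t$ gives mass $1/2$ to $[-t,t]$, some point of that interval has $w \leq 2U(0)$.
By the Lipschitz bound, $w \leq 8U(0)$ within distance $R/2$ of this point, and in particular on $[-R/4, R/4]$.
Choose a cutoff $0 \leq \chi \leq 1$ supported in $[-R/4, R/4]$, equal to $1$ on $[-R/8, R/8]$, with
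$|D^j \chi| \leq CR^{-j}$.
Then $|D^j(\chi w)| \leq CR^{-j} U(0)$, and
\[
  D^j U = P_t * D^j(\chi w) + D^j P_t * ((1 - \chi) w) .
\]
At $0$, each of the two terms is at most $CR^{-j} U(0)$ in absolute value.
\end{proof}

\end{document}
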